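\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}}

\begin{document}

\title[Steady expansion into vacuum]{On steady solutions to the Boltzmann equation for a gas expanding into vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
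We study the steady expansion of a hard-sphere gas from a sphere into vacuum, as described by the nonlinear Boltzmann equation. For every Knudsen number and every spherically symmetric emission with finite moments, we construct a non-negative solution, without truncating the collision kernel. We then prove the far-field behavior predicted by Hamel-Willis and Edwards-Cheng in 1966: the temperature along the flow freezes at a positive value, while the temperature across the flow decays like the inverse of the distance. The coefficient of this decay is computed from the terminal speed distribution. Finally, the variance of the speeds of the escaping molecules is shown to tend to zero with the Knudsen number.
\end{abstract}

\maketitle

\section{Introduction}

The steady flow from a spherical source into vacuum is the basic model for free jets and molecular beams. In 1966, Hamel-Willis \cite{HW} and Edwards-Cheng \cite{EC} found by hypersonic moment approximations that such a flow always leaves local equilibrium, however dense the source is; see also Freeman \cite{Fr}. In their description the temperature parallel to the flow \emph{freezes} at a positive value. The perpendicular temperature decays like $r^{-1}$ with the distance $r$, which is neither the adiabatic rate $r^{-4/3}$ nor the collisionless rate $r^{-2}$. Sone-Sugimoto \cite{SS} later computed the evaporation from a sphere into vacuum for the BGK model over the whole range of Knudsen numbers. As far as we know, the far-field picture has not been proved for the Boltzmann equation, and even the existence of the flow at a general Knudsen number has remained open.

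In this paper we settle both questions for hard spheres. We consider
\begin{equation}\label{BE}
v\cdot\nabla_xF=\la Q(F,F),\qquad |x|>1,\ v\in\R^3,
\end{equation}
where $F=F(x,v)\geq0$ is the velocity distribution and $\la>0$ is the inverse Knudsen number. The sphere emits a given distribution,
\begin{equation}\label{BC}
F=F_b\quad\text{for } |x|=1,\ v\cdot x>0,
\end{equation}
and absorbs the molecules which return to it. No molecule comes in from infinity. The collision operator is $Q(F,F)=Q^+(F,F)-\nu F$, with
\[
Q^+(F,F)=\frac1{4\pi}\int_{\R^3}\int_{\Sp}|g|F(v')F(v_*')\,d\sigma dv_*,\qquad \nu=\nu_F=\int_{\R^3}|g|F(v_*)\,dv_*,
\]
where $g=v-v_*$, $v'=\frac12(v+v_*+|g|\sigma)$ and $v_*'=\frac12(v+v_*-|g|\sigma)$.

Some notation is needed to state the results. All functions of $(x,v)$ are spherically symmetric, that is, invariant under $(x,v)\mapsto(Ox,Ov)$ for $O\in O(3)$. We evaluate them at $x=re_1$ and regard them as functions of $(r,v)$ which are symmetric about the axis $e_1$. We put
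\[
u=v\cdot x/|x|,\qquad w=(|v|^2-u^2)^{1/2},\qquad s=u/|v|,
\]
and
\[
\av{\varphi}(r)=r^2\int_{\R^3}\varphi F(r,v)\,dv,\qquad M_k=\av{|v|^k},\qquad
\|F\|_k=\sup_{R\geq1}\Big(\frac1R\int_R^{2R}M_k^{5/2}dr\Big)^{2/5}.
\]
The datum, extended by zero to $u\leq0$, is only assumed to satisfy
\begin{equation}\label{data}
F_b\geq0,\qquad 0<\int_{\R^3}(1+|v|)^kF_b\,dv<\infty\quad\text{for all }k\geq0,
\end{equation}
and we write $[J_b,\Pi_b,E_b]=\int[u,u^2,u|v|^2]F_b\,dv$. Let $t_\pm(x,v)\in[0,\infty]$ be the time at which the ray $x\pm tv$, $t>0$, meets the unit sphere. By a \emph{solution} we mean a function $F\geq0$ such that
\begin{equation}\label{adm}
\int_1^\infty r^{-2}M_0M_k\,dr<\infty\quad\text{for all }k\geq0,
\end{equation}
and such that, almost everywhere,
\begin{equation}\label{mild}
F(x,v)=\one_{t_-<\infty}\,e^{-\la I(t_-)}F_b(x-t_-v,v)+\la\int_0^{t_-}e^{-\la I(t)}Q^+(F,F)(x-tv,v)\,dt,
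\end{equation}
where $I(t)=\int_0^t\nu(x-t'v,v)\,dt'$. The vacuum condition at infinity is contained in \eqref{mild}. By \eqref{adm}, the gain and loss terms are separately integrable with any polynomial weight, so \eqref{BE} holds in the sense of distributions.

Our first result gives existence with no smallness condition.

\begin{theorem}\label{th.ex}
Assume \eqref{data}. For every $\la>0$, the problem \eqref{BE}, \eqref{BC} with vacuum at infinity has a solution. Every solution satisfies $\|F\|_k<\infty$ for all $k\geq0$. Its fluxes $J=\av{u}$ and $E=\av{u|v|^2}$ do not depend on $r$, and
\begin{equation}\label{JE}
\Pi_b^2/E_b\leq J\leq J_b,\qquad \Pi_b^2/J_b\leq E\leq E_b.
\end{equation}
\end{theorem}

For evaporation, $F_b$ is a Maxwellian at rest and \eqref{JE} gives $J/J_b\geq\pi/8$. Thus at least this fraction of the emitted flux escapes, whatever the Knudsen number.

To describe the far field we use two pairs of temperatures,
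\[
\Theta_\parallel=\frac{\av{u^3}}J-\frac{\av{u^2}^2}{J^2},\quad \Theta_\perp=\frac{\av{uw^2}}{2J},\qquad
T_\parallel=\frac{\av{u^2}}{M_0}-\frac{J^2}{M_0^2},\quad T_\perp=\frac{\av{w^2}}{2M_0}.
\]
The first pair belongs to the molecules crossing a sphere and is continuous in $r$. The second pair consists of the usual kinetic temperatures. These are defined only for almost every $r$, so we average them over the gas in a shell: for $a>1$ let
$[h]_{R,a}=\int_R^{aR}hM_0\,dr\big/\int_R^{aR}M_0\,dr$.

\begin{theorem}\label{th.far}
Let $F$ be any solution. There is a non-zero measure $F_\infty=f_\infty(\xi)d\xi$ on the half line $\{\xi e_1:\xi>0\}$, with $f_\infty\in L^1$ and all moments finite, such that
\begin{equation}\label{conv}
\lim_{R\to\infty}\frac1R\int_R^{2R}\Big|\av{\varphi}-\int\varphi\,dF_\infty\Big|^{5/2}dr=0
\end{equation}
for every continuous $\varphi(v)$ of polynomial growth. Let $\Theta_\infty>0$ and $T_\infty>0$ be the variances of the probability densities proportional to $\xi f_\infty$ and to $f_\infty$, and let $n_\infty=\int f_\infty d\xi$. Then
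\begin{equation}\label{law1}
\lim_{r\to\infty}\Theta_\parallel=\Theta_\infty,\qquad
\lim_{r\to\infty}r\Theta_\perp=\frac{\la}{12J}\iint|\xi-\xi_*|^3f_\infty(\xi)f_\infty(\xi_*)\,d\xi d\xi_*>0,
\end{equation}
and for every $a>1$,
\begin{equation}\label{law2}
\lim_{R\to\infty}[T_\parallel]_{R,a}=T_\infty,\qquad
\lim_{R\to\infty}[rT_\perp]_{R,a}=\frac{\la}{2n_\infty}\int w\arccos(s)\,Q^+(F_\infty,F_\infty)(dv)>0.
\end{equation}
\end{theorem}

The last result says that a dense source produces a beam with a single speed.

\begin{theorem}\label{th.cold}
Fix $F_b$ satisfying \eqref{data}. The supremum of $\Theta_\infty$ over all solutions with parameter $\la$ tends to zero as $\la\to\infty$.
\end{theorem}

We do not address uniqueness. Nor do we prove the rate $\Theta_\infty\sim\la^{-4/5}$ expected from the terminal Mach number law of Anderson-Fenn \cite{AF}.

Let us review the related mathematical literature. Exterior stationary problems were solved near a non-zero Maxwellian at infinity by Ukai-Asano \cite{UA} and Ukai-Yang-Zhao \cite{UYZ}. Their hydrodynamic limits were obtained by Esposito-Guo-Marra \cite{EGM} and, very recently, by Dong-Ni-Zhang \cite{DNZ}. Maslova \cite{Ma} treated stationary problems at large Knudsen number. These results are perturbative, whereas the present flow is in general close neither to a Maxwellian nor to a collisionless flow. For large data, Arkeryd-Cercignani-Illner \cite{ACI} constructed measure solutions in a slab for a truncated kernel. Arkeryd-Nouri used the entropy dissipation to obtain $L^1$ solutions in a slab \cite{AN1}, in bounded domains with a truncation at small velocities \cite{AN2}, and between two coaxial cylinders without that truncation \cite{AN3}. The last work is the closest to Theorem \ref{th.ex}, but its domain has a bounded cross-section. A time-dependent counterpart of freezing, for homoenergetic flows, is discussed by James-Nota-Vel\'azquez \cite{JNV}.

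We now explain the main points of the proof, which makes no use of entropy. The conservation laws do not control the mass, and the main danger is a dense cloud of slow molecules, possibly very far from the sphere. The first point is a bound on the optical depth $\la\int r^{-2}M_0\,dr$. The classical multiplier $u$ (cf.~\cite{LP}) shows that the radial momentum flux increases outwards. Together with the vacuum condition, this forces $J$ and $E$ to be bounded below, so that fast molecules are present at every radius. A Povzner inequality \cite{Po,Bo} then limits the amount of gas which they can cross. The usual isotropic inequality leaves an error involving the tangential energy, for which there is no pointwise bound. We therefore use a weight $|v|^3\psi(s)$ which decreases along rays and whose error term carries a factor $u^2$.

The second point is to exclude concentration at zero velocity. Since the optical depth is finite, some very long range of small speeds is optically thin. We test the equation with $(\de^2+|v|^2)^{-1/2}$, where $\de$ lies in that range. Only collisions between molecules of comparable speeds have the wrong sign, and the thinness allows us to absorb them. This bounds the density in $L^2$.

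The third point is the construction itself. We apply a fixed point theorem to measures, as in \cite{ACI}, but we truncate only the number $\la$, so that the {\it a priori} estimates remain valid. Compactness at large velocities comes from the smallness of the gain term in high polynomial weights. This mechanism goes back to Arkeryd-Esposito-Pulvirenti \cite{AEP} and was used for steady states by Duan-Liu \cite{DL}; we prove the version needed here. A mass balance shows that the fixed point has no singular part. The law $r^{-1}$ then follows from the balance of angular momentum.

Section \ref{sec.st} contains the {\it a priori} estimates and the proof of Theorem \ref{th.ex}. Theorems \ref{th.far} and \ref{th.cold} are proved in Section \ref{sec.far}. The estimates on a single collision and on line integrals are collected in the appendix, Section \ref{sec.app}.

\medskip
\noindent{\it Notations.} The letters $C$ and $c$ stand for positive constants which may change from line to line. We write $\E$ for the average over $\sigma\in\Sp$, and
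\[
W=(|v|^2+|v_*|^2)^{1/2},\qquad \Delta\phi=\E[\phi(v')+\phi(v_*')]-\phi(v)-\phi(v_*).
\]
For a function $K(v,v_*)$ we put $\avv{K}=r^4\iint KF(v)F(v_*)\,dvdv_*$. The same notation is used when $F=F(r,dv)$ is a measurable family of non-negative axisymmetric measures. In that case $Q^+$ is defined by $r^4\int\varphi\,Q^+(F,F)=\avv{|g|\E\varphi(v')}$. Moments of another family $G$ are written $\av{\cdot}_G$.

\section{Steady problem}\label{sec.st}

\subsection{Transport along rays and flux identities}
Let $D=v\cdot\nabla_x$. Then
\[
Dr=u,\qquad D|v|=0,\qquad D(rw)=0,\qquad Du=w^2/r.
\]
In particular $u$ and $s$ increase along rays, and $s\to1$ on a ray which escapes to infinity.

Let $F$ be a family of measures satisfying \eqref{adm}. With $\nu=\nu_F$ and $j_+=uF_b\,dv$, define
\[
\CR\varphi(x,v)=\int_0^{t_+}\varphi(x+tv,v)\,e^{-\la\int_0^t\nu(x+t'v,v)dt'}dt,\qquad
S=\de_{r=1}\otimes j_++\la r^2Q^+(F,F)(r,dv)\,dr.
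\]
The source $S$ does not charge $\{v=0\}$. We define $G=\CT_\la F$ by
\begin{equation}\label{dual}
\int_1^\infty\av{\varphi}_G\,dr=\int\CR\varphi\,dS\quad\text{for all }\varphi(r,v)\geq0.
\end{equation}
If $F$ is a function, the change of variables $x\mapsto x+tv$ shows that $G$ is the right-hand side of \eqref{mild}. Hence solutions are exactly the functions satisfying \eqref{adm} and $F=\CT_\la F$. We shall often use that $\CR(\la\nu)\leq1$.

\begin{lemma}\label{lem.T}
Let $F$ satisfy \eqref{adm}. Then \eqref{dual} defines a family of measures $G$, and there is an absolute constant $C$ such that for $k\geq0$,
\begin{equation}\label{mom}
\int|v|^{k-1}dS+\|G\|_k\leq C\int|v|^kF_b\,dv+C(1+k)^{-2/9}\la\int_1^\infty r^{-2}\avv{W^k}\,dr.
\end{equation}
If $S$ is restricted to $\{r>a\}$ with $a>1$, the first term on the right is absent and the last integral runs over $(a,\infty)$.

If moreover $\la\int_1^\infty r^{-2}(M_0+M_4)\,dr\leq A$, then
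\begin{equation}\label{beam}
\av{\one_{|v|\geq c_0}}_G\geq c_A,\qquad r^2\nu_G(r,v)\geq c_A,
\end{equation}
where $c_0\in(0,1)$ depends on $F_b$, and $c_A>0$ on $F_b$ and $A$. These lower bounds hold already for the part of $G$ generated by $j_+$.
\end{lemma}

\begin{proof}
The bound on $S$ is Lemma \ref{lem.dir} with $\chi=1$. Let $\zeta(r)\geq0$ be supported in $[R,2R]$, and let $X\zeta$ be its ray integral as in Lemma \ref{lem.X}. Then $\CR(\zeta|v|^k)\leq|v|^{k-1}X\zeta(x,v/|v|)$. On the unit sphere, for $s>0$, we have $X\zeta\leq s^{-1}\|\zeta\|_{L^1}$. We use this for $j_+$, and Lemmas \ref{lem.dir} and \ref{lem.X} for the rest of $S$. It follows that $\int\CR(\zeta|v|^k)\,dS$ is at most $R^{2/5}\|\zeta\|_{L^{5/3}}$ times the right-hand side of \eqref{mom}. So the measure defined by \eqref{dual} has an absolutely continuous marginal in $r$, and \eqref{mom} follows by duality. The restricted source is treated in the same way.

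Choose $c_0$ such that $F_b$ has positive integral over $V=\{c_0\leq u\leq|v|\leq1/c_0\}$. A ray leaving the sphere with velocity in $V$ keeps $c_0\leq u\leq1/c_0$. Since $dt=dr/u$, it satisfies $\la\int\nu\,dt\leq2A/c_0^2$. Therefore
\[
\av{\varphi(|v|)}_G\geq c_0^2e^{-2A/c_0^2}\int_V\varphi(|v|)F_b\,dv\quad\text{for }\varphi\geq0.
\]
This proves \eqref{beam}, because $\inf_{\xi\geq0}\int_V|\xi-|v||F_b\,dv>0$.
\end{proof}

In particular, every solution has $\|F\|_k<\infty$ for all $k$. Next, weight $S$ by the survival factor $\exp(-\la\int_0^{t_+}\nu\,dt)$ and transport it to the ends of the rays. This gives a measure $j_-(dv)$ for the molecules returning to the sphere, and a measure $j_\infty(d\xi)$ for the speeds of those which escape.

\begin{lemma}\label{lem.flux}
Let $\|F\|_k<\infty$ for all $k$, and let $G=\CT_\la F$. Let $\phi(r,v)$ be absolutely continuous along rays, with supremum and total variation on each ray at most $C(1+|v|)^k$. Suppose that $\phi$ has a limit $\phi_\infty(|v|)$ along escaping rays. Then $\av{u\phi}_G$ is absolutely continuous, and
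\begin{equation}\label{green}
\frac d{dr}\av{u\phi}_G=\av{D\phi}_G-\la\av{\nu\phi}_G+\la r^2\int\phi\,Q^+(F,F).
\end{equation}
Each term on the right has norm at most $C\int(1+|v|)^kdS$ in $L^1(1,\infty)$. Moreover,
\[
\av{u\phi}_G(1)=\int\phi\,d(j_+-j_-),\qquad \av{u\phi}_G(\infty)=\int\phi_\infty\,dj_\infty.
\]
\end{lemma}

\begin{proof}
The functions $\CR|D\phi|$ and $\CR(\la\nu|\phi|)$ are at most $C(1+|v|)^k$, which gives the $L^1$ bounds. By Lemma \ref{lem.X}, $\nu$ is locally integrable on every ray. Hence $\CR(\la\nu\phi-D\phi)$ equals $\phi$ minus the end value of $\phi$ times the survival factor. Apply this to $\zeta(r)\phi$, where $\zeta\in C^1[1,\infty)$ is constant for large $r$, and integrate against $S$. The result is the weak form of \eqref{green} with the stated boundary values.
\end{proof}

For a solution, \eqref{green} reads
\begin{equation}\label{flux}
\frac d{dr}\av{u\phi}=\av{D\phi}+\frac{\la}{2r^2}\avv{|g|\Delta\phi}.
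\end{equation}
If $\phi\geq0$ and $D\phi\leq0$, integration gives
\begin{equation}\label{lyap}
-\frac\la2\int_1^\infty r^{-2}\avv{|g|\Delta\phi}\,dr\leq\int\phi\,dj_+.
\end{equation}

\subsection{A uniform estimate on the optical depth}
In this subsection all constants depend only on $F_b$.

\begin{lemma}\label{lem.depth}
Every solution satisfies \eqref{JE}. The function $\Pi=\av{u^2}$ is non-decreasing, and
\begin{gather}
\Pi\leq C,\qquad M_0\geq c,\qquad M_4\geq c,\qquad \int_1^\infty\av{w^2}\frac{dr}r\leq C,\label{basic}\\
\la\int_1^\infty r^{-2}M_0M_4\,dr\leq C(1+\la).\label{depth}
\end{gather}
\end{lemma}

\begin{proof}
Take $\phi=1$, $|v|^2$ and $u$ in \eqref{flux}. We get
\[
J=\int dj_\infty\leq J_b,\qquad E=\int\xi^2dj_\infty\leq E_b,\qquad \Pi'=\av{w^2}/r.
\]
Since $j_-$ is carried by $\{u\leq0\}$, we also have
\[
\Pi_b\leq\Pi(1)\leq\Pi(\infty)=\int\xi\,dj_\infty\leq(JE)^{1/2}.
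\]
This proves \eqref{JE}. Together with $J^2\leq\Pi M_0$ and $E^2\leq\Pi M_4$, it proves \eqref{basic}.

By axial symmetry $\av{v}=Je_1$, so Jensen's inequality gives
\begin{equation}\label{jensen}
r^2\nu\geq M_0|v|-J.
\end{equation}
We have $M_2\leq(M_0M_4)^{1/2}$ and $JM_3\leq(\Pi M_0)^{1/2}(M_2M_4)^{1/2}\leq C(M_0M_4)^{3/4}$. Since $W^3\geq|v|^3+|v_*|^3$, it follows that
\begin{equation}\label{D}
\CD:=\avv{|g|W^3}\geq2M_0M_4-2JM_3\geq M_0M_4-C.
\end{equation}
Let $\phi_1$ be the weight of Lemma \ref{lem.pov} with $\eta=1/1200$. Using $\avv{W^4}\leq4M_0M_4$, we obtain
\[
\avv{|g|\Delta\phi_1}\leq-\frac1{50}\CD+\frac1{100}M_0M_4+C\Pi M_2\leq-\frac1{200}M_0M_4+C.
\]
As $\phi_1\geq0$ and $D\phi_1\leq0$, the estimate \eqref{depth} follows from \eqref{lyap}.
\end{proof}

\subsection{A uniform estimate at small velocities}
Set
\[
\CN(F)=\int_1^\infty r^{-2}(1+M_0)(M_0+M_4)\,dr.
\]

\begin{lemma}[{\it a priori} estimate]\label{lem.ap}
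For every $\Lambda>0$ there is $C_*=C_*(F_b,\Lambda)$ such that every solution with $0<\la\leq\Lambda$ satisfies $\la\CN(F)\leq C_*$.
\end{lemma}

\begin{proof}
Constants now depend on $F_b$ and $\Lambda$. By Lemma \ref{lem.depth}, it suffices to bound $\la\int r^{-2}M_0^2\,dr$. That lemma also gives $\la\int r^{-2}(M_0+M_4)\,dr\leq C$. So \eqref{beam} holds for $F$, and with \eqref{jensen} it yields
\begin{equation}\label{nu}
r^{-2}M_0|v|\leq C\nu.
\end{equation}
The optical depth of the molecules with speed at most $\beta$ is
\[
\tau(\beta)=\la\int_1^\infty r^{-2}\av{\one_{|v|\leq\beta}}\,dr\leq C.
\]
For $\de>0$, let $\omega$, $U$ and $\Gamma\geq1$ be as in Lemma \ref{lem.slow}, and put
\[
\CG_\de=\la\int_1^\infty r^{-2}\avv{U(W)\Gamma}\,dr.
\]
This is finite by \eqref{adm}.

\step{Step 1. A thin range of speeds.}
We claim that there are $\epsilon_0>0$ and $C_1$ such that, for $0<\de\leq\beta\leq c_0$,
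\begin{equation}\label{thin}
\tau(\beta)-\tau(\de^5)\leq\epsilon_0\quad\Longrightarrow\quad \CG_\de\leq C_1\beta^{-4},\quad \tau(\de)\leq C_1\de\beta^{-4}.
\end{equation}
We have $D\omega=0$ and $\int\omega\,dj_+\leq\int F_b\,dv$. So \eqref{lyap} and Lemma \ref{lem.slow} give
\[
\CG_\de\leq C+C\la\int_1^\infty r^{-2}\avv{U(W)\one_{\min(|v|,|v_*|)>W/20}}\,dr.
\]
If $W<20\de^5$, then $U(W)\leq20W^4$. If $W>\beta$, then $U(W)\leq\beta^{-4}W^4$. By \eqref{depth}, these pairs contribute at most $C\beta^{-4}$. For the other pairs, both speeds lie in $(\de^5,\beta]$, and $U(W)\leq20^5U(|v|)$. Thus, with $\zeta(r)=\la r^{-2}\av{\one_{\de^5<|v|\leq\beta}}$,
\[
\CG_\de\leq C\beta^{-4}+C\int_1^\infty\av{\zeta U(|v|)}\,dr=C\beta^{-4}+C\int\CR\big(\zeta U(|v|)\big)\,dS.
\]
Here $\|\zeta\|_{L^1}\leq\epsilon_0$, and $\zeta|v|\leq C\la\nu$ by \eqref{nu}. Hence
\[
\CR\big(\zeta U(|v|)\big)\leq C\,\frac{U(|v|)}{|v|}\min\{1,X\zeta\}.
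\]
The integral of this against $j_+$ is at most $C$. For the rest of $S$ we use $U(|v'|)\leq U(W)$, Lemma \ref{lem.dir} with $k=0$, and \eqref{X2}. The result is
\[
\CG_\de\leq C\beta^{-4}+C\epsilon_0^{1/6}\CG_\de,
\]
which gives the first bound in \eqref{thin} for small $\epsilon_0$. If $|v_*|\leq\de$ and $|v|\geq c_0$, then $U(W)\Gamma\geq c/\de$. So \eqref{beam} implies $\CG_\de\geq c\,\tau(\de)/\de$, and the second bound follows.

\step{Step 2. Choice of the range.}
Let $\beta_0=\min\{c_0,\epsilon_0/C_1\}$ and $\beta_{j+1}=\beta_j^{25}$. Since $\tau\leq C$, there is an integer $N=N(F_b,\Lambda)$ such that $\tau(\beta_j)-\tau(\beta_{j+1})\leq\epsilon_0$ for some $j<N$. Apply \eqref{thin} with $\beta=\beta_j$ and $\de=\beta_j^5$. It gives
\[
\tau(\beta_N)\leq\tau(\beta_j^5)\leq C_1\beta_j\leq\epsilon_0.
\]
Now \eqref{thin} applies with $\beta=\beta_N$ and every $\de\leq\beta_N$. As $\de\to0$, $U(W)$ increases to $1$ for $W>0$. Therefore $\la\int r^{-2}M_0^2\,dr\leq C_1\beta_N^{-4}$.
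\end{proof}

\subsection{Existence}
We use the Schauder-Tychonoff theorem in the following form \cite[\S7]{GD}. Let $\CK$ be a non-empty convex subset of a Hausdorff locally convex space. Then every continuous map from $\CK$ into a compact subset of $\CK$ has a fixed point.

\begin{proof}[Proof of Theorem \ref{th.ex}]
In view of Lemmas \ref{lem.T} and \ref{lem.depth}, only existence remains to be proved. Denote the given parameter by $\Lambda$. Put $A=C_*+1$ and
\[
\la(F)=\min\{\Lambda,A/\CN(F)\},\qquad \CT F=\CT_{\la(F)}F.
\]
Summation over dyadic intervals shows that
\begin{equation}\label{tail}
\int_R^\infty r^{-2}M_kM_l\,dr\leq CR^{-1}\|F\|_k\|F\|_l,\qquad R\geq1.
\end{equation}

\step{Step 1. An invariant set.}
Since $\la(F)\CN(F)\leq A$, Lemma \ref{lem.T} provides $A_1,c_1>0$, independent of $F$, such that
\[
\|\CT F\|_0+\|\CT F\|_4\leq A_1,\qquad \av{|v|}_{\CT F}\geq c_1.
\]
Suppose that $\|F\|_0+\|F\|_4\leq A_1$. For even $k\geq4$ we have
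\[
\avv{W^k}\leq2M_0M_k+C_kM_2M_{k-2},\qquad \|F\|_{k-2}\leq A_1^{2/k}\|F\|_k^{1-2/k}.
\]
Then \eqref{mom} and \eqref{tail} give
\[
\|\CT F\|_k\leq C\Lambda A_1k^{-2/9}\|F\|_k+C_k\big(1+\|F\|_k^{1-2/k}\big),
\]
where $C$ does not depend on $k$. The first coefficient is at most $1/2$ for $k\geq k_0$. For these $k$ we can choose $B_k$ such that $\|F\|_k\leq B_k$ implies $\|\CT F\|_k\leq B_k$. Hence $\CT$ maps the convex set
\[
\CK=\big\{F(r,dv)\geq0:\ \|F\|_0+\|F\|_4\leq A_1,\ M_1\geq c_1\text{ a.e.},\ \|F\|_k\leq B_k\text{ for even }k\geq k_0\big\}
\]
into itself. This set contains $\CT_\Lambda0$.

On the linear span of $\CK$ we use the seminorms $\|\av{\varphi}\|_{L^2(r^{-2}dr)}$, where $\varphi$ runs through a countable dense subset of $C_0(\R^3)$. This is a metrizable locally convex topology. Let $F_n\to F$ in $\CK$. The moment bounds and interpolation show that $\av{\varphi}_{F_n}\to\av{\varphi}_F$ in $L^{9/4}(1,R)$, for every $R$ and every continuous $\varphi$ of polynomial growth. Along a subsequence, $F_n(r)\to F(r)$ narrowly and with all moments, for almost every $r$. By \eqref{tail}, $\CN$ is continuous and bounded on $\CK$. So $\la(F)$ is continuous and bounded below by some $\la_0>0$.

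\step{Step 2. Compactness.}
Let $F\in\CK$ and $G=\CT F$. From $r^2\nu\geq M_1-M_0|v|$ we get $c_1r^{-2}|v|^{-1}\leq\nu|v|^{-1}+r^{-2}M_0$. Integration against $G$ gives
\[
c_1\int_1^\infty r^{-2}\av{|v|^{-1}}_G\,dr\leq\la_0^{-1}\int|v|^{-1}dS+C\|F\|_0\|G\|_0\leq C.
\]
The part of a line on which $r\leq R$ and $|s|\leq\eta$ has length at most $2R\eta$. Thus $\int_1^R\av{\one_{|s|\leq\eta}}_G\,dr\leq CR\eta$ by \eqref{dual} and \eqref{mom}. If $|u|\leq\eta^2$, then $|v|\leq\eta$ or $|s|\leq\eta$. Consequently
\begin{equation}\label{graze}
\int_1^R\av{\one_{|u|\leq\eta^2}}_G\,dr\leq C_R\,\eta.
\end{equation}

Let $\varphi$ be a smooth compactly supported function of $(u,|v|^2)$ which vanishes near $u=0$. Lemma \ref{lem.flux} with $\phi=\varphi/u$ bounds $\av{\varphi}_G$ in $W^{1,1}(1,R)$, uniformly in $F\in\CK$. By \eqref{graze}, axial symmetry and uniform approximation, the functions $\av{\varphi}_G$ form a precompact subset of $L^1(1,R)$ for each $\varphi\in C_0(\R^3)$. The moment bounds extend this to $L^2(r^{-2}dr)$ and to continuous $\varphi$ of polynomial growth.

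By a diagonal argument and the Riesz representation theorem, every sequence in $\CT\CK$ has a subsequence converging to a family of measures. The limit belongs to $\CK$ by Fatou's lemma and the convergence of $M_1$. By \eqref{graze}, it does not charge $\{v=0\}$.

\step{Step 3. Continuity.}
Let $F_n\to F$ in $\CK$, and let $\nu_n,\CR_n,S_n$ correspond to $F_n$ and $\la(F_n)$. We may pass to subsequences. By Step 2, it is enough to prove that
\[
\int\Psi_n\,dS_n\to\int\Psi\,dS,\qquad \Psi_n=\CR_n\varphi,\quad\Psi=\CR\varphi,
\]
for continuous $\varphi$ with compact support in $\{r>1,\ v\neq0\}$. The functions $\Psi_n$ and $\Psi$ are uniformly bounded.

The function $r^2\nu_n$ is Lipschitz in $v$ with constant $\av{1}_{F_n}$. Hence $\sup_{|v|\leq R}|\nu_n-\nu|\to0$ in $L^{9/4}(1,R)$ for every $R$. The second bound in \eqref{X1} then shows that $\Psi_n\to\Psi$ uniformly for bounded $r$. The same bound, with $\nu$ approximated by continuous functions, shows that $\Psi(r,\cdot)$ is continuous outside the cone of rays tangent to the unit sphere. This cone meets every sphere in a set of zero area. So $K(r,v,v_*)=|g|\E\Psi(r,v')$ is continuous in $(v,v_*)$, and $|K|\leq C|g|$.

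It follows that $\avv{K}_{F_n}\to\avv{K}_F$ for almost every $r$. These functions are bounded in $L^{5/4}(1,R)$, and \eqref{tail} controls the region $r>R$. We can therefore pass to the limit in
$\int\Psi\,dS_n=\int\Psi\,dj_++\la(F_n)\int r^{-2}\avv{K}_{F_n}dr$. Also $\int|\Psi_n-\Psi|\,dS_n\to0$, by \eqref{mom} and \eqref{tail}. Thus $\CT$ is continuous, and it has a fixed point $F\in\CK$. Write $\la=\la(F)$.

\step{Step 4. The fixed point is a solution.}
Let $F=F^a+F^s$ be the Lebesgue decomposition with respect to $dr\,dv$. For fixed $v_*$, the image of $dv\,d\sigma$ under $(v,\sigma)\mapsto v'$ is absolutely continuous. Indeed, the direction of $v'-v_*=\frac12|g|(g/|g|+\sigma)$ is uniformly distributed, and its length is proportional to $|g|$. Hence $Q^+(F,F)-Q^+(F^s,F^s)$ is absolutely continuous.

Absolutely continuous sources, and $j_+$, generate functions through \eqref{dual}. So $F^s\leq H$, where $H$ is generated by $\la r^2Q^+(F^s,F^s)\,dr$. Since $\CR(\la\nu)\leq1$,
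\[
\int_1^\infty\av{\nu_{F^a}+\nu_{F^s}}_{F^s}\,dr\leq\int_1^\infty\av{\nu}_H\,dr\leq\int_1^\infty r^2\int Q^+(F^s,F^s)\,dr=\int_1^\infty\av{\nu_{F^s}}_{F^s}\,dr<\infty.
\]
By Lemma \ref{lem.T}, $\nu_{F^a}\geq c_Ar^{-2}$. Therefore $F^s=0$, and $F$ is a solution with parameter $\la\in(0,\Lambda]$. If $\la<\Lambda$, then $\la\CN(F)=A>C_*$, contrary to Lemma \ref{lem.ap}. Hence $\la=\Lambda$, and Theorem \ref{th.ex} is proved.
\end{proof}

\section{Far-field problem}\label{sec.far}

Throughout this section $F$ is an arbitrary solution.

\begin{proof}[Proof of Theorem \ref{th.far}]
The distribution of $|v|$ under $S$ is absolutely continuous, and hence so is $j_\infty$. Define $f_\infty(\xi)d\xi=\xi^{-1}j_\infty(d\xi)$. Its moments are finite by \eqref{mom}, and $\int\xi f_\infty d\xi=J>0$. Since $F_\infty$ is non-zero and has no atoms, the four constants in \eqref{law1} and \eqref{law2} are positive.

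\step{Step 1. Convergence to the terminal distribution.}
Fix $b>1$. Split $S=S_1+S_2$ according to $r\leq b$ or $r>b$, and let $F=F_1+F_2$ be the corresponding splitting in \eqref{dual}. Lemma \ref{lem.T} and \eqref{tail} give $\|F_2\|_k\leq C_k/b$.

A ray starting in $\{r\leq b\}$ reaches a radius $r>2b$ if and only if $t_+=\infty$. It does so once, at a time $t(r)$. Its velocity $v(r)$ in the local frame then satisfies $w(r)\leq b|v|/r$ and $u(r)\geq|v|/2$. We may assume that $\varphi$ is axisymmetric. By dominated convergence, as $r\to\infty$,
\[
\av{\varphi}_{F_1}(r)=\int_{t_+=\infty}\frac{\varphi(v(r))}{u(r)}e^{-\la\int_0^{t(r)}\nu\,dt}dS_1\longrightarrow\int_{t_+=\infty}\frac{\varphi(|v|e_1)}{|v|}e^{-\la\int_0^\infty\nu\,dt}dS_1.
\]
The right-hand side tends to $\int\varphi\,dF_\infty$ as $b\to\infty$. This proves \eqref{conv}.

We need a quadratic version of \eqref{conv}. Let $K(y,v,v_*)$ be measurable, continuous in $(v,v_*)$, and such that $|K|\leq C\min\{1,y^{-2}\}(1+W)^k$. Then
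\begin{equation}\label{quad}
\lim_{R\to\infty}\int_{1/R}^\infty\avv{K(y,\cdot,\cdot)}(Ry)\,dy=\int_0^\infty\iint K(y,v,v_*)\,F_\infty(dv)F_\infty(dv_*)\,dy.
\end{equation}
Indeed, by the bounds on $\|F\|_0$ and $\|F\|_k$, the regions $y<\epsilon$ and $y>1/\epsilon$ contribute $O(\epsilon)$. On $[\epsilon,1/\epsilon]$ the integrand is bounded in $L^{5/4}$. By \eqref{conv}, every sequence $R\to\infty$ has a subsequence along which $(Ry)^2F(Ry,\cdot)\to F_\infty$ narrowly and with all moments, for almost every $y$. Vitali's theorem now gives \eqref{quad}.

\step{Step 2. The flux temperatures.}
Lemma \ref{lem.flux} gives $\av{u^2}\to\int\xi\,dj_\infty$ and $\av{u^3}\to\int\xi^2dj_\infty$. So $\Theta_\parallel\to\Theta_\infty$. Next take $\phi=w^2$ in \eqref{flux}. Since $Dw^2=-2uw^2/r$,
\[
\frac d{dr}\big(r^2\av{uw^2}\big)=\frac\la2\avv{|g|\Delta w^2},\qquad \Delta w^2=\frac13|g|^2-\frac12(g_2^2+g_3^2).
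\]
Integrate over $(1,R)$, divide by $R$, and use \eqref{quad} with $K=\one_{y<1}|g|\Delta w^2$. We find
\[
R\av{uw^2}(R)\to\frac\la6\iint|\xi-\xi_*|^3f_\infty(\xi)f_\infty(\xi_*)\,d\xi d\xi_*.
\]
This completes the proof of \eqref{law1}.

\step{Step 3. The kinetic temperatures.}
We have $M_0T_\parallel=\Pi-J^2/M_0$ and $M_0\geq c$. So the first limit in \eqref{law2} follows from \eqref{conv}. For the second, let
\[
\Phi_R(x,v)=|x\wedge v|^2\int_0^\infty\one_{|x+tv|<R}\,dt.
\]
This function is continuous in $v$, and it satisfies
\[
D\Phi_R=-r^2w^2\one_{r<R},\qquad 0\leq\Phi_R\leq2R|v|\min\{r,R\}^2,\qquad \Phi_R(Ry,v)=R^3\Phi_1(y,v).
\]
Integrate \eqref{flux} over $(1,\infty)$ with $\phi=\Phi_R$. The boundary term is $O(R)$ at $r=1$ and zero at infinity. Hence
\[
\frac1{R^2}\int_1^Rr^2\av{w^2}\,dr=O(R^{-1})+\frac\la2\int_{1/R}^\infty y^{-2}\avv{|g|\Delta\Phi_1(y,\cdot)}(Ry)\,dy.
\]
We apply \eqref{quad} to the last integral. The loss term disappears in the limit, because $\Phi_1$ vanishes on the support of $F_\infty$. For $w>0$, Fubini's theorem gives
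\[
\int_0^\infty y^{-2}\Phi_1(y,v)\,dy=\frac{w^2}{2|v|}\int_0^\infty\frac{d\ell}{1+2s\ell+\ell^2}=\frac12w\arccos s.
\]
Therefore $R^{-2}\int_1^Rr^2\av{w^2}\,dr\to\kappa/2$, where $\kappa=\la\int w\arccos(s)\,Q^+(F_\infty,F_\infty)(dv)$. An integration by parts yields
\[
R^{-1}\int_R^{aR}r\av{w^2}\,dr\to(a-1)\kappa.
\]
Since $R^{-1}\int_R^{aR}M_0\,dr\to(a-1)n_\infty$, we obtain \eqref{law2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.cold}]
Let $\la\geq1$. The constants below depend neither on $\la$ nor on the solution. By axial symmetry and the monotonicity of $\Pi$,
\[
J^2\Theta_\infty=JE-\Pi(\infty)^2\leq JE-\Pi(r)^2=\frac12\avv{uu_*|g|^2}\leq\CD(r),
\]
with $\CD$ as in \eqref{D}. Let $\phi_2$ be the weight of Lemma \ref{lem.pov}, with $\eta\leq1/360$. By \eqref{pov2}, \eqref{D} and \eqref{basic},
\[
\frac1{10}J^2\Theta_\infty\leq\frac1{10}\CD\leq-\avv{|g|\Delta\phi_2}+C\eta+C_\eta\av{w^2}.
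\]
Multiply this by $\zeta(r)/r$, where $\zeta\in C_c^1(1,\infty)$, $0\leq\zeta\leq1$ and $\zeta\not\equiv0$, and integrate. By \eqref{flux},
\[
\avv{|g|\Delta\phi_2}=\frac{2r^2}\la\Big(\frac d{dr}\av{u\phi_2}-\av{D\phi_2}\Big),\qquad |\av{u\phi_2}|+|\av{D\phi_2}|\leq C_\eta M_4.
\]
Lemma \ref{lem.depth} gives $\int r^{-2}M_4\,dr\leq C$ for $\la\geq1$. So, after an integration by parts, the collision term contributes at most $C_{\eta,\zeta}/\la$. Using \eqref{JE} and the last bound in \eqref{basic}, we arrive at
\[
\Theta_\infty\leq\frac{C_{\eta,\zeta}}\la+C\eta+C_\eta\Big(\int_1^\infty\zeta\,\frac{dr}r\Big)^{-1}.
\]
We first let $\la\to\infty$, then $\int\zeta\,dr/r\to\infty$, and finally $\eta\to0$.
\end{proof}

\section{Appendix}\label{sec.app}

We first record some elementary facts about one collision with $g\neq0$ and $\sigma$ uniformly distributed. The velocities $v'$ and $v_*'$ have the same law. Each Cartesian component of $v'$ is uniform on an interval of length $|g|$. The quantity $|v'|^2=\frac12W^2+\frac12|g|(v+v_*)\cdot\sigma$ is uniform on a possibly degenerate subinterval of $[0,W^2]$ with midpoint $W^2/2$. Hence
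\begin{equation}\label{convex}
\E H(|v'|^2)\leq W^{-2}\int_0^{W^2}H(t)\,dt\quad\text{for convex }H.
\end{equation}
In particular, $2\E|v'|^3\leq\frac45W^3$. This is the angular averaged Povzner inequality, cf.~\cite{Bo}. The first lemma gives two anisotropic versions of it.

\begin{lemma}\label{lem.pov}
Let $0<\eta<1/2$. There are positive functions $\psi_1,\psi_2\in C^1[-1,1]$, with $\psi_1$ non-increasing, and a constant $K_\eta$, such that $\phi_i=|v|^3\psi_i(s)$ satisfy
\begin{align}
|g|\Delta\phi_1&\leq-\tfrac1{50}|g|W^3+3\eta W^4+K_\eta(u^2|v_*|^2+u_*^2|v|^2),\label{pov1}\\
|g|\Delta\phi_2&\leq-\tfrac15|g|W^3+9\eta W^4+K_\eta(u^2w_*^2+u_*^2w^2).\label{pov2}
\end{align}
\end{lemma}

\begin{proof}
All terms are continuous and homogeneous of degree four. By compactness of $\{W=1\}$, it suffices to prove strict inequality where $W=1$ and the factor of $K_\eta$ vanishes. The case $g=0$ is trivial.

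Let $\psi_1$ decrease from $1$ on $\{s\leq0\}$ to $0.7$ on $\{s\geq\eta\}$. Then $\psi_1\leq1-0.3\cdot\one_{s>0}+\one_{0<s<\eta}$. If $u+u_*\geq0$, the reflection $\sigma_1\mapsto-\sigma_1$ shows that $\E[|v'|^3\one_{u'>0}]\geq\frac12\E|v'|^3$. The event $0<u'<\eta$ has probability at most $\eta/|g|$. Therefore
\[
2|g|\E\phi_1(v')\leq0.85\cdot0.8|g|+2\eta=0.68|g|+2\eta\quad\text{if }u+u_*\geq0.
\]
Up to exchanging $v$ and $v_*$, there are three cases to check.
\begin{itemize}
\item If $u=u_*=0$, then $\phi_1(v)+\phi_1(v_*)=|v|^3+|v_*|^3\geq2^{-1/2}>0.7$.
\item If $v_*=0$ and $u\geq0$, then $\phi_1(v)\geq0.7$.
\item If $v_*=0$ and $u<0$, then $\phi_1(v)=1$, while $2\E\phi_1(v')\leq0.8$.
\end{itemize}
In each case $|g|\Delta\phi_1\leq-\frac1{50}|g|+2\eta$. This proves \eqref{pov1}.

Let $1\leq\psi_2\leq2$, with $\psi_2=2$ at $s=0,\pm1$, and $\psi_2=1$ unless $|s|<\eta$ or $1-s^2<\eta^2$. Then $\phi_2(v')=|v'|^3$ unless $|v_1'|<\eta$ or $|v_2'|<\eta$. So $2|g|\E\phi_2(v')\leq0.8|g|+8\eta$. The factor of $K_\eta$ vanishes only if one velocity is zero, or $u=u_*=0$, or $w=w_*=0$. In each case $\phi_2(v)+\phi_2(v_*)\geq1$. This proves \eqref{pov2}.
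\end{proof}

The next lemma is the corresponding estimate at small velocities.

\begin{lemma}\label{lem.slow}
For $\de>0$ let $m=\min\{|v|,|v_*|\}$ and
\[
\omega(v)=(\de^2+|v|^2)^{-1/2},\qquad U(t)=\frac{t^5}{(\de^2+t^2)^{5/2}},\qquad \Gamma=\Big(\frac{\de^2+W^2}{\de^2+m^2}\Big)^{1/2}.
\]
Then, with absolute constants,
\[
|g|\Delta\omega\leq-c\,U(W)\Gamma+CU(W)\one_{m>W/20}.
\]
\end{lemma}

\begin{proof}
Assume $m=|v_*|$ and $W>0$. Put $a=(\de^2+W^2)^{1/2}$, $b=1/\omega(v)$ and $b_*=1/\omega(v_*)$. Then $\de\leq b_*\leq b\leq a$ and $b^2+b_*^2=a^2+\de^2$. Let
\[
p=a+\de,\quad d=a-\de=W^2/p,\qquad p_1=b+b_*,\quad d_1=b-b_*.
\]
We have $p_1^2-p^2=d^2-d_1^2\geq0$ and $bb_*\leq p^2/2$. By \eqref{convex},
\begin{equation}\label{om}
\Delta\omega\leq\frac4p-\frac1b-\frac1{b_*}=\frac4p-\frac4{p_1}-\frac{d_1^2}{bb_*p_1}\leq\frac{2(d^2-d_1^2)}{p^2p_1}-\frac{d_1^2}{bb_*p_1}.
\end{equation}
Thus $\Delta\omega\leq2d^2/p^3\leq2W^4/a^5$ in all cases. This is enough if $m>W/20$, since then $\Gamma\leq20$.

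Let $m\leq W/20$. As $mp/(b_*+\de)\leq ma/b_*\leq W$, we have
\[
a-b\leq b_*-\de=\frac{m^2}{b_*+\de}\leq\frac mWd.
\]
Hence $d_1\geq0.9d$, and \eqref{om} gives
\[
\Delta\omega\leq\frac{d^2-2d_1^2}{bb_*p_1}\leq-\frac{W^4}{20a^4b_*}.
\]
Since $|g|\geq0.9W$ and $\Gamma=a/b_*$, the lemma follows.
\end{proof}

The following lemma shows that the gain term spreads the directions, and that it is small in high polynomial weights.

\begin{lemma}\label{lem.dir}
There is an absolute constant $C$ such that, for $k\geq0$ and $\chi\geq0$,
\[
|g|\,\E\big[|v'|^{k-1}\chi(v'/|v'|)\big]\leq C(1+k)^{-2/9}W^k\|\chi\|_{L^3(\Sp)}.
\]
\end{lemma}

\begin{proof}
Let $q=(v+v_*)/2$ and $\varrho=|g|/2>0$. In polar coordinates $v'=tn$,
\[
|g|\,\E f(v')=\frac1\pi\int_{\R^3}f(y)\,\de(|y-q|^2-\varrho^2)\,dy=\frac1{2\pi}\int_{\Sp}\sum_{t_\pm>0}\frac{t_\pm^2f(t_\pm n)}{\sqrt Z}\,\one_{Z>0}\,dn,
\]
where now $t_\pm=q\cdot n\pm\sqrt Z$ and $Z=(q\cdot n)^2-|q|^2+\varrho^2$. So the left-hand side of the claim equals $\int h_k\chi\,dn$ for a density $h_k\leq W^kh_0$.

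If $\varrho\geq|q|$, only $t_+$ can be positive, and $t_+\leq2\sqrt Z$. Hence $h_0\leq1/\pi$. If $\varrho<|q|$, put $z=n\cdot q/|q|$ and $z_0=(1-\varrho^2/|q|^2)^{1/2}$. Then
\[
h_0=\frac{z\,\one_{z>z_0}}{\pi(z^2-z_0^2)^{1/2}}\leq\frac{\one_{z>z_0}}{\pi(z-z_0)^{1/2}}.
\]
In both cases $\|h_k\|_{L^{7/4}}\leq CW^k$, which suffices for $k\leq3$. For $k\geq3$, \eqref{convex} gives $\|h_k\|_{L^1}\leq CW^k/(k+1)$. Interpolation yields $\|h_k\|_{L^{3/2}}\leq C(1+k)^{-2/9}W^k$, and H\"older's inequality ends the proof.
\end{proof}

It remains to estimate the integrals of a radial function along rays.

\begin{lemma}\label{lem.X}
For $\zeta\geq0$ on $(0,\infty)$, $x\neq0$ and $n\in\Sp$, let $X\zeta(x,n)=\int_0^\infty\zeta(|x+\ell n|)\,d\ell$. If $\zeta$ is supported in $[R,2R]$, then
\begin{equation}\label{X1}
\|X\zeta(x,\cdot)\|_{L^3(\Sp)}\leq CR^{2/5}\|\zeta\|_{L^{5/3}},\qquad X\zeta(x,n)\leq CR^{5/9}\|\zeta\|_{L^{9/4}}.
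\end{equation}
With no condition on the support,
\begin{equation}\label{X2}
\|\min\{1,X\zeta(x,\cdot)\}\|_{L^3(\Sp)}\leq C\|\zeta\|_{L^1}^{1/6}.
\end{equation}
The constants are absolute.
\end{lemma}

\begin{proof}
Let $s=n\cdot x/|x|$, and let $p=|x|(1-s^2)^{1/2}$ be the distance from the line to the origin. Then
\[
X\zeta\leq2\int\zeta(r)k(r,s)\,dr,\qquad k=\frac{r\,\one_{r>p}}{(r^2-p^2)^{1/2}}\leq\frac{\one_{|s|>s_0}}{(s^2-s_0^2)^{1/2}},\qquad s_0=\Big(1-\frac{r^2}{|x|^2}\Big)_+^{1/2}.
\]
For \eqref{X1} we may take $R=1$ by scaling. Then $k^2\leq2/(r-p)$ for $r>p$, so $\sup_s\int_1^2k^\gamma dr\leq C_\gamma$ for $0<\gamma<2$. The choice $\gamma=9/5$ gives the second bound. Also $\sup_r\int_{-1}^1k^{3/4}ds\leq C$. H\"older's inequality gives
\[
\int\zeta k\,dr\leq\Big(\int\zeta^{5/3}k^{3/4}dr\Big)^{1/3}\Big(\int_1^2k^{15/8}dr\Big)^{2/5}\Big(\int\zeta^{5/3}dr\Big)^{4/15}.
\]
Taking the cube and integrating in $s$, we obtain the first bound.

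Finally, $\int_{-1}^1|s|k\,ds\leq2$, so $\int_{-1}^1|s|X\zeta\,ds\leq4\|\zeta\|_{L^1}$. Hence, for any $\eta>0$,
\[
\int_{-1}^1\min\{1,X\zeta\}^3ds\leq2\eta+4\|\zeta\|_{L^1}/\eta.
\]
The choice $\eta=\|\zeta\|_{L^1}^{1/2}$ gives \eqref{X2}.
\end{proof}

\end{document}
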